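\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Ent}{\mathrm{Ent}}
\newcommand{\Vol}{\mathrm{Vol}}
\newcommand{\Syst}{\mathrm{Syst}}
\newcommand{\Rad}{\mathrm{Rad}}
\newcommand{\inj}{\mathrm{inj}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\eps}{\varepsilon}
\newcommand{\wt}{\widetilde}

\title{Entropy versus volume via normal fibers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The monodromy entropy of a fibered closed hyperbolic $3$--manifold is shown to be at most $10^{14}\cdot\log(2+R+1/s)/R$ times the volume, where $s$ is the systole and $R\geq1$ is the harmonic mean of one plus the injectivity radius. This strengthens an inequality of Yi Liu, whose form corresponds to $R=1$. It follows that the ratio of entropy to volume tends to zero as the systole grows, and also along arithmetic manifolds of growing degree and congruence manifolds of growing volume. The proof uses normal surfaces and hyperbolic geometry.
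\end{abstract}

\maketitle

\section{Introduction}

A closed hyperbolic $3$--manifold that fibers over a circle carries two basic measures of complexity, its volume and the entropy of its pseudo-Anosov monodromy. This paper concerns upper bounds for the second in terms of the first.

Throughout, $M$ is a connected, closed, orientable hyperbolic $3$--manifold. We write $\Syst(M)$ for the length of its shortest closed geodesic, and $\inj(x)$ for the injectivity radius at $x$. For a fibered class $\phi\in H^1(M;\mathbb Z)$, we write $\Ent(\phi)$ for the entropy of the monodromy. If $\phi$ is primitive, this is the logarithm of the stretch factor, and $\Ent(m\phi)=\Ent(\phi)/m$ for positive integers $m$.

Kojima \cite{Kojima} proved that $\Ent(\phi)$ and $\Vol(M)$ are comparable once the fiber $S$ and a lower bound for the systole are fixed. In one direction, Kojima and McShane \cite{KM} obtained $\Vol(M)\leq3\pi|\chi(S)|\cdot\Ent(\phi)$; see \cite{BB,Rudd} for refinements. In the other direction, Liu \cite[Theorem 1.1]{Liu} removed all dependence on the fiber, by means of Heegaard Floer homology:
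\begin{equation}\label{Liu_general}
\Ent(\phi)\leq10^{20}\cdot\Vol(M)\cdot\log\left(3+\frac1{\Syst(M)}\right).
\end{equation}
For arithmetic $M$, he proved
\begin{equation}\label{Liu_arithmetic}
\Ent(\phi)\leq\mathrm{const}\cdot\Vol(M)
\end{equation}
with a universal constant \cite[Theorem 1.2]{Liu}. To our knowledge these are the best known bounds of this kind. See \cite{BHS} for related Floer-theoretic bounds for fibered knots.

The coefficient of the volume in (\ref{Liu_general}) has the right order for small systole \cite[Section 10]{Liu}. For large systole it stays bounded away from zero. We show that it can be replaced by a coefficient tending to zero, and that it suffices for the injectivity radius to be large on most of $M$. Define the \emph{mean radius} $\Rad(M)$ by
$$\frac1{\Rad(M)}=\frac1{\Vol(M)}\int_M\frac{\mathrm{dvol}(x)}{1+\inj(x)}.$$
Note that $\Rad(M)\geq1+\Syst(M)/2$.

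\begin{theorem}\label{main}
Every fibered class $\phi$ of an orientable closed hyperbolic $3$--manifold $M$ satisfies
$$\Ent(\phi)\leq10^{14}\cdot\frac{\Vol(M)}{\Rad(M)}\cdot\log\left(2+\Rad(M)+\frac1{\Syst(M)}\right).$$
\end{theorem}

For $a\geq2$, the function $R\mapsto\log(a+R)/R$ decreases on $[1,\infty)$. Replacing $\Rad(M)$ by $1$ therefore gives (\ref{Liu_general}) for every $M$, with $10^{14}$ in place of $10^{20}$. The main gain is the factor $1/\Rad(M)$. Recall that manifolds $M_n$ \emph{Benjamini--Schramm converge} to $\HH^3$ if, for each $r>0$, the proportion of the volume of $M_n$ where $\inj<r$ tends to zero. This is equivalent to $\Rad(M_n)\to\infty$.

\begin{corollary}\label{main_corollary}
\begin{enumerate}
\item If $\Syst(M)\geq2$, then every fibered class $\phi$ satisfies
$$\Ent(\phi)\leq10^{15}\cdot\Vol(M)\cdot\frac{\log\Syst(M)}{\Syst(M)}.$$
\item Let $M_n$ Benjamini--Schramm converge to $\HH^3$, with systoles bounded away from zero, or more generally with $\log(1+1/\Syst(M_n))=o(\Rad(M_n))$. Then $\Ent(\phi_n)/\Vol(M_n)\to0$ for any fibered classes $\phi_n$ of $M_n$.
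\end{enumerate}
\end{corollary}

The inequality (\ref{Liu_arithmetic}) improves in a similar way.

\begin{theorem}\label{main_arithmetic}
Let $M$ be an arithmetic orientable closed hyperbolic $3$--manifold, and let $\phi$ be a fibered class of $M$.
\begin{enumerate}
\item If the invariant trace field has degree $d$, then, with a universal constant $C$,
$$\Ent(\phi)\leq C\cdot\Vol(M)\cdot\frac{\log d}{d}.$$
\item Among congruence manifolds $M$, the ratio $\Ent(\phi)/\Vol(M)$ tends to zero as $\Vol(M)\to\infty$, uniformly in $\phi$.
\item Among congruence covers $M$ of a fixed arithmetic manifold $M_0$, with sufficiently large volume,
$$\Ent(\phi)\leq C(M_0)\cdot\Vol(M)\cdot\frac{\log\log\Vol(M)}{\log\Vol(M)}.$$
\end{enumerate}
\end{theorem}

We do not know whether the rate $(\log R)/R$ in Theorem \ref{main} is optimal. Also, the proof of (\ref{Liu_general}) in \cite[Section 9]{Liu} passes through an estimate that is additive over the Margulis tubes. That estimate can be better than ours when $M$ has a few extremely short geodesics.

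Theorem \ref{main} is the combination of two technical results, which are linked by a weighted count of tetrahedra. We call a simplicial triangulation $\TT$ of $M$ \emph{fine} if its tetrahedra are geodesic and have diameter at most $1/10$. The \emph{weight} of a tetrahedron $\Delta$ is
$$\kappa(\Delta)=\begin{cases}0&\text{if }\inj<1/20\text{ everywhere on }\Delta,\\ \left(1+\min_\Delta\inj\right)^{-1}&\text{otherwise.}\end{cases}$$
Let $t(\TT)$ be the number of tetrahedra and $w(\TT)$ their total weight. From now on, put
$$\eps=\min(1,\Syst(M)).$$

\begin{theorem}\label{ent_vs_tri}
For any fine triangulation $\TT$ of $M$, any fibered class $\phi$, and any $\Lambda\geq1$,
$$\Ent(\phi)\leq256\cdot w(\TT)\cdot\log\Lambda+\frac{512\cdot t(\TT)}{\eps\Lambda}.$$
\end{theorem}

\begin{theorem}\label{vol_vs_tri}
Every $M$ has a fine triangulation $\TT$ with
$$t(\TT)\leq10^{10}\cdot\frac{\Vol(M)}{\eps^3},\qquad w(\TT)\leq10^{10}\cdot\frac{\Vol(M)}{\Rad(M)}.$$
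\end{theorem}

\subsection*{Methods}
Theorem \ref{vol_vs_tri} comes from a Delaunay triangulation with variable mesh. The substance of the paper is Theorem \ref{ent_vs_tri}. We move a fiber through $n$ periods of the infinite cyclic cover, and estimate how much its curves are stretched along the way. No Floer homology is used.

\subsubsection*{Sweeping}
The fiber moves by \emph{exchanges}, each of which replaces some disks and annuli by others with the same boundary. The size of an exchange measures only that boundary. We construct a sequence of exchanges in which each tetrahedron is involved a bounded number of times. The construction draws on the sweepouts between normal surfaces of Rubinstein, Thompson and Stocking \cite{Rubinstein,Thompson,Stocking}, and on Gabai's thin position \cite{Gabai}. Its closest precursor is the work of Lackenby and Purcell \cite{LP}, from which we take the plan of sweeping through a maximal family of normal fibers and crossing each parallel region in a single move. Their estimates depend on the genus, so we give complete proofs of the statements we need.

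\subsubsection*{The cost of an exchange}
As in \cite{LP}, the difficulty is that an annulus with short boundary can be very wide. We handle it by comparing the annulus with the axis of its core in $\HH^3$. The cost of an exchange is then the logarithm of its size plus the number of earlier seams it erases, up to constants and a term $\log(1/\eps)$. Each seam is erased only once.

\subsubsection*{Grouping}
Where the injectivity radius is about $R$, about $R$ consecutive small exchanges cannot create an essential loop. They combine into a single exchange, whose average cost is of order $\log R$ rather than $R$. This is the source of the decay. In the same way, arbitrarily many consecutive exchanges inside Margulis tubes combine into one.

\subsection*{Organization}
Section \ref{Sec-prelim} sets up notation in the cyclic cover. Section \ref{Sec-exchange} introduces exchanges, Section \ref{Sec-transfer} estimates their cost, and Section \ref{Sec-sweep} constructs the sweep. Theorems \ref{ent_vs_tri}, \ref{vol_vs_tri}, \ref{main} and \ref{main_arithmetic} are proved in Sections \ref{Sec-ent_vs_tri}, \ref{Sec-vol_vs_tri}, \ref{Sec-main} and \ref{Sec-arithmetic}, in that order.

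\section{Fibers in the infinite cyclic cover}\label{Sec-prelim}

Until the end of Section \ref{Sec-ent_vs_tri}, we fix a fine triangulation $\TT$ of $M$ and a fibered class $\phi$ with fiber $S$. We may assume that $\phi$ is primitive.

\subsection{The monodromy entropy}
Let $X\cong S\times\mathbb R$ be the infinite cyclic cover dual to $\phi$, and let $\tau$ generate its deck group. We lift the triangulation, with its weights, to $X$ and to the universal cover $\HH^3$. A \emph{lift} of a connected subset of $X$ is a component of its preimage in $\HH^3$.

The group $\Pi=\pi_1(X)=\pi_1(S)$ acts on $\HH^3$. After fixing a hyperbolic structure on $S$, it also acts on $\HH^2$. We denote distance by $\dist$ in $\HH^3$ and by $d$ in $\HH^2$. For a loop $\alpha$ in $X$, let $|\alpha|$ be the translation length on $\HH^2$ of the corresponding conjugacy class. On free homotopy classes, $\tau$ acts as the pseudo-Anosov monodromy or its inverse. Hence, for any $\alpha$ homotopic to an essential simple closed curve of $S$,
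\begin{equation}\label{growth}
\Ent(\phi)=\lim_{n\to\infty}\frac1n\log|\tau^n\alpha|;
\end{equation}
see \cite[Theorem 14.23]{FM}.

A connected subset of $X$ is \emph{elementary} if its fundamental group has trivial or cyclic image in $\Pi$.

\begin{lemma}\label{light}
If finitely many tetrahedra of $X$ have total weight less than $1/2$, then every component of their union is elementary.
\end{lemma}

\begin{proof}
On each of these tetrahedra, either $\inj<1/20$ everywhere or $\inj>1$ everywhere. So a component contains tetrahedra of only one kind. Since $0.104$ is a Margulis number for $M$ \cite{Meyerhoff}, a component of the first kind projects into a Margulis tube, and is elementary. Suppose that a component consists of $k$ tetrahedra of the second kind. One of them has weight less than $1/(2k)$, so $\inj>2k-1\geq k$ on it. The component has diameter at most $k/10$, so it lies in an embedded ball.
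\end{proof}

\subsection{Surfaces and fillings}
By a \emph{fiber} in $X$ we mean any closed embedded surface whose inclusion is a homotopy equivalence. A fiber $F$ separates the two ends of $X$, and its preimage $\wt F\subset\HH^3$ is its universal cover. Two disjoint fibers cobound a product \cite[Sections 3 and 5]{Waldhausen}. Every sphere in $X$ bounds a ball. Since $X$ embeds in $\mathbb R^3$, it contains no closed one-sided surface.

A closed embedded surface is \emph{admissible} if its components are one fiber and finitely many spheres. Every component is $\pi_1$--injective, so compressing an admissible surface along a disk only splits off a sphere, and the result is admissible.

Let $\Sigma$ be a closed surface transverse to the triangulation. It meets the edges in \emph{points}, and the faces in \emph{arcs} and \emph{circles}. A \emph{piece} of $\Sigma$ is a component of its intersection with a closed tetrahedron. An arc is \emph{returning} if its two ends lie on the same edge. We call $\Sigma$ \emph{filled} if it has no circles and all its pieces are disks. We call it \emph{normal} if it is filled and has no returning arcs. Unlike the usual convention, this allows pieces with more than four sides.

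A \emph{filling} of $\Sigma$ is a filled surface with the same arcs as $\Sigma$. It is unique up to \emph{normal isotopy}, meaning ambient isotopy that preserves every simplex.

\begin{lemma}\label{filling}
A filling of an admissible surface is admissible. There exists a normal fiber.
\end{lemma}

\begin{proof}
Remove the circles by compressions, innermost first. Then compress along each curve on the boundary of a tetrahedron, slightly inside the tetrahedron, again innermost first. Discard the closed components inside tetrahedra, which are necessarily spheres. This produces an admissible filling.

Now take a fiber with the least number of points, and pass to the fiber component of its filling. If that had a returning arc, an isotopy across an outermost one would remove two points.
\end{proof}

\section{Exchanges of fibers}\label{Sec-exchange}

In this section we define the moves between fibers, and show when several of them combine into one. All fibers are transverse to the triangulation. A curve on a fiber is called \emph{transverse} if it misses the points and crosses the arcs and circles transversely.

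\begin{definition}
An \emph{exchange} between fibers $F$ and $F'$ is a compact subsurface $U$ of both, with transverse boundary, such that no component of $U$ is elementary, and the complementary components of $U$ in $F$ and in $F'$ are disks and annuli.

The \emph{size} of $U$ is the largest of three numbers: the number of crossings of $\partial U$ with the $2$--skeleton, the number of pieces of $F$ meeting $\partial U$, and the number of pieces of $F'$ meeting $\partial U$. The \emph{support} of $U$ is the set of tetrahedra meeting $\partial U$.
\end{definition}

Complementary components are taken with their boundaries. The definition is symmetric in $F$ and $F'$. A piece of one fiber contained in the interior of $U$ is also a piece of the other. An exchange of size zero has $F=F'$, and may be omitted.

\begin{lemma}\label{recognition}
Let $F,F'$ be fibers, and let $\gamma\subset F$ be a transverse closed $1$--manifold. Let $U$ be the closure of the union of the nonelementary components of $F\setminus\gamma$. If $U\subset F'$, then $U$ is an exchange between $F$ and $F'$.
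\end{lemma}

\begin{proof}
The essential curves of $\gamma$ cut $F$ into parts, and the other curves bound disks. Removing the maximal such disks from a part leaves a component of $F\setminus\gamma$, which is elementary exactly when the part is an annulus. All other components lie in disks. As $F$ is not a torus, $U$ is nonempty and its complement in $F$ consists of disks and annuli.

In either fiber, an inessential curve of $\partial U$ bounds a disk. This disk contains no component of $U$, so it is a complementary component. Thus the two complements have the same number of disk components. They also have the same Euler characteristic, so the remaining components in $F'$ are annuli.
\end{proof}

\begin{lemma}\label{matching}
Let $U$ be an exchange between $F$ and $F'$, and let $Y'$ be a complementary component of $U$ in $F'$. Then $U$ has a complementary component $Y$ in $F$ with $\partial Y=\partial Y'$, and each lift of $Y'$ has the same boundary as a lift of $Y$. If $Y'$ is an annulus, then $Y$ and $Y'$ are essential annuli.
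\end{lemma}

\begin{proof}
As just observed, the inessential curves of $\partial U$ are precisely the boundaries of the complementary disks, in either fiber. If $Y'$ is an annulus, its boundary curves are therefore essential. They are homotopic, so they cobound an annulus $Y$ in $F$. It contains no component of $U$, so it is a complementary component. The stabilizer of a lift of $Y'$ is a maximal cyclic subgroup of $\Pi$, and is its own normalizer. It thus preserves exactly one lift of each boundary curve. These two lines bound a lift of $Y$ as well.
\end{proof}

\begin{lemma}\label{composition}
Let $U_i$ be an exchange of size $p_i$ between $F_{i-1}$ and $F_i$, for $1\leq i\leq r$. Suppose that the union of all the tetrahedra in their supports has only elementary components. Then there is an exchange between $F_0$ and $F_r$ of size at most $p_1+\cdots+p_r$, with support contained in the union of the supports.
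\end{lemma}

\begin{proof}
By induction we may assume $r=2$. Shrink $U_2$ slightly, so that $\partial U_1$ and $\partial U_2$ meet transversely in $F_1$ and away from the $2$--skeleton. This preserves size and support. Let $\gamma$ be the boundary of a thin regular neighborhood of $\partial U_1\cup\partial U_2$ in $F_1$, and define $U\subset F_1$ from $\gamma$ as in Lemma \ref{recognition}. The components of the neighborhood are elementary, and so are the complementary components of each $U_i$. Hence $U\subset U_1\cap U_2$. Applying Lemma \ref{recognition} to both $F_0$ and $F_2$ shows that $U$ is an exchange between them.

The claim about supports is clear. A crossing of $\partial U_i$ with the $2$--skeleton gives two crossings of $\gamma$, and only the one inside $U_i$ can lie on $\partial U$. Finally, consider a piece of $F_0$ meeting $\partial U$. If it misses $\partial U_1$, it lies in the interior of $U_1$, so it is a piece of $F_1$, and then it meets $\partial U_2$. There are thus at most $p_1+p_2$ such pieces. The same holds for $F_2$.
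\end{proof}

\section{The transfer estimate}\label{Sec-transfer}

The purpose of this section is to bound how much one exchange can stretch curves (Proposition \ref{transfer}).

For $x\in\HH^3$, let $x^*$ be the barycenter of the open simplex containing $x$, and put
$$\rho(x,y)=1+\dist(x^*,y^*).$$
The function $\rho$ is invariant under $\Pi$ and under normal isotopies. It is at most $2$ on each tetrahedron.

\begin{definition}
A \emph{gauge of stretch $m$} on a fiber $F$ consists of a $\Pi$--equivariant function $u\colon\wt F\to\HH^2$, not necessarily continuous, and a set $\MM$ of pieces of $F$, called \emph{marked}, with the following properties.
\begin{itemize}
\item[(G1)] If $x,y$ lie on one lifted piece, then $d(u(x),u(y))\leq m$.
\item[(G2)] If $x,y$ lie in one component of the complement in $\wt F$ of the lifted marked pieces, then $d(u(x),u(y))\leq m\,\rho(x,y)$.
\end{itemize}
\end{definition}

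Property (G1) is what controls lengths of curves. Property (G2) lets us cross an unmarked region at the cost of the ambient distance, however wide the region is on the surface.

\begin{proposition}\label{transfer}
Let $U$ be an exchange of size $p\geq1$ between $F$ and $F'$. Let $(u,\MM)$ be a gauge of stretch $m$ on $F$. Let $k$ be the number of marked pieces disjoint from $U$, and put $q=p+k$. Then $F'$ has a gauge of stretch $(4q/\eps)^4\,m$ with at most $|\MM|-k+p$ marked pieces.
\end{proposition}

We keep this notation for the rest of the section, and set $K=49q^3/\eps^2$.

\begin{lemma}\label{extension}
Let $\wt Y'$ be a lift of a complementary component $Y'$ of $U$ in $F'$. Then $u|_{\partial\wt Y'}$ extends to a function $u'$ on $\wt Y'$, equivariant under the stabilizer of $\wt Y'$, such that
$$d(u'(x),u'(y))\leq Km\,\rho(x,y)\qquad\text{for all }x,y\in\wt Y'.$$
\end{lemma}

\begin{proof}
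If $Y'$ is a disk, $\partial\wt Y'$ is covered by at most $p$ lifted pieces of $F$, so its image under $u$ has diameter at most $pm$. Take $u'$ to be constant on the interior, equal to one of the boundary values.

Suppose that $Y'$ is an annulus. Let $Y\subset F$ and $\wt Y$ be given by Lemma \ref{matching}. Let $c$ generate the stabilizer of $\wt Y$, and let $\ell\geq\eps$ be its translation length on $\HH^3$. Fix a crossing $z$ of $\partial\wt Y$ with the $2$--skeleton. The boundary path from $z$ to $cz$ consists of at most $p$ subarcs, each in a lifted piece. Therefore $\ell\leq p/10$ and $d(u(z),c\,u(z))\leq pm$.

\emph{Step 1. A model function.}
Parametrize the axis of $c$ in $\HH^3$ by arclength in the direction of translation. Let $s(x)\in\mathbb R$ be the coordinate of the nearest point projection of $x^*$ to the axis. Define
$$v(x)=c^{\lfloor(s(x)-s(z))/\ell\rfloor}\,u(z)\in\HH^2.$$
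This function is $c$--equivariant. The projection is $1$--Lipschitz, so with $L=pm/\eps\geq m$ we have
\begin{equation}\label{model}
d(v(x),v(y))\leq\left(\frac{|s(x)-s(y)|}{\ell}+1\right)pm\leq L\,\rho(x,y).
\end{equation}
Put $\xi(x)=d(u(x),v(x))$ for $x\in\wt F$. Then $\xi$ is $c$--invariant, $\xi(z)=0$, and $\xi$ varies by at most $3L$ on each lifted piece. We claim that
\begin{equation}\label{error}
\xi\leq24q^2L/\eps\qquad\text{on }\partial\wt Y.
\end{equation}
Granting this, take $u'=v$ on the interior of $\wt Y'$. By (\ref{model}) and $\rho\geq1$, the required inequality holds with the constant $(48q^2/\eps+1)L\leq Km$.

\emph{Step 2. Cutting the annulus.}
Let $C\subset Y$ be the union of $\partial Y$ and the parts of the marked pieces in $Y$. Take a thin regular neighborhood of $C$ in $Y$. The essential curves of its frontier cut $Y$ into annuli. After removing the disks bounded by inessential frontier curves, these annuli are alternately components of the neighborhood and of its complement.

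We obtain distinct components $C_0,\dots,C_r$ of $C$, with $\partial Y\subset C_0\cup C_r$, and connected subsurfaces $O_1,\dots,O_r$ of $Y\setminus C$, with $O_i$ adjacent to the neighborhoods of $C_{i-1}$ and $C_i$. Each of them carries $\pi_1(Y)$, so their preimages $\wt C_i$ and $\wt O_i$ in $\wt Y$ are connected. For $0<i<r$, the set $C_i$ is a union of marked pieces disjoint from $U$. Hence $r\leq k+1\leq q$.

The $2$--skeleton cuts $\partial\wt Y$ into subarcs, which fall into at most $p$ orbits under $c$. Let $Z_i$ be the union of the lifted pieces containing one of these subarcs in $\wt C_i$, together with the lifted marked pieces contained in $\wt C_i$. Any other lifted marked piece misses $\wt C_i$: each component of its intersection with $\wt Y$ that lies in $\wt C_i$ would reach $\partial\wt Y$. Thus $Z_i\supset\wt C_i$. The set $Z_i$ is connected and $c$--invariant, and its pieces fall into at most $q$ orbits. Any two of its pieces are therefore joined by a chain of at most $q$ pieces, after translating one by a power of $c$. In particular, $\xi$ varies by at most $3qL$ on $Z_i$.

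\emph{Step 3. Crossing the unmarked regions.}
In a chain of $q+1$ distinct pieces of $Z_i$, two lie in the same orbit. So some $c^j$ with $j\neq0$ moves a point of $Z_i$ by a distance $\delta\leq q/5$. If that point lies at distance $b$ from the axis, the displacement formula for loxodromic isometries gives
$$\sinh(\delta/2)\geq\cosh(b)\sinh(|j|\ell/2)\geq e^b\eps/4.$$
Hence $b\leq q/10+\log(2/\eps)\leq q/10+1/\eps$. It follows that, for any $x$ on a lifted piece meeting $Z_i$, the point $x^*$ lies within $3q/10+1/\eps\leq2q/\eps$ of the axis.

Choose $x,y\in\wt O_i$ on lifted pieces meeting $Z_{i-1}$ and $Z_i$, respectively. Translating $y$ by a power of $c$, we arrange $|s(x)-s(y)|\leq\ell$. Then $\rho(x,y)\leq1+4q/\eps+\ell\leq6q/\eps$. By (G2) and (\ref{model}),
$$|\xi(x)-\xi(y)|\leq(m+L)\,\rho(x,y)\leq12qL/\eps.$$
Summing over the at most $2q$ sets $Z_i$ and the at most $q$ regions $\wt O_i$, we see that on $\partial\wt Y$ the function $\xi$ varies by at most
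$$2q\cdot3qL+q\,(6L+12qL/\eps)\leq24q^2L/\eps.$$
This proves (\ref{error}).
\end{proof}

\begin{proof}[Proof of Proposition \ref{transfer}]
Define $u'=u$ on the preimage $\wt U$ of $U$, and extend it equivariantly over $\wt F'$ by Lemma \ref{extension}. Let $\MM'$ consist of the members of $\MM$ in the interior of $U$, together with all pieces of $F'$ meeting $\partial U$. Then $|\MM'|\leq|\MM|-k+p$.

Consider a component of the complement in $\wt F'$ of the new lifted marked pieces. It misses $\partial\wt U$. If it lies in some $\wt Y'$, then (G2) holds on it with constant $Km$. Otherwise it lies in $\wt U$, and we claim that it misses the old marked pieces. Indeed, if a piece of $F$ meets $\partial U$, then each component of its intersection with $U$ meets $\partial U$, and so lies in a member of $\MM'$. Hence (G2) is inherited from $u$.

Property (G1) holds with constant $m$ for lifted pieces in the interior of $\wt U$, and with constant $2Km$ for those disjoint from $\wt U$. Let $Q$ be a lifted piece of $F'$ meeting $\partial\wt U$. The set $Q\cap\wt U$ is covered by the lifted pieces of $F$ that lie in the same tetrahedron and meet $\partial\wt U$. There are at most $p$ of these. The rest of $Q$ is covered by the pairwise disjoint sets $Q\cap\wt Y'$, on each of which $u'$ varies by at most $2Km$. Since $Q$ is connected, any two of its points are joined by a chain of at most $p$ sets of the first kind and $p+1$ of the second. So $u'$ varies on $Q$ by at most
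$$pm+2(p+1)Km\leq197\,q^4\eps^{-2}m\leq(4q/\eps)^4m.\qedhere$$
\end{proof}

\section{Sweeping by exchanges}\label{Sec-sweep}

Fix a normal fiber $F_0$. For large $n$, the fibers $F_0$ and $\tau^nF_0$ are disjoint, and the compact region $X_n$ between them contains a vertex. Let $t_n$ be the number of tetrahedra meeting $X_n$. This section establishes the following statement.

\begin{proposition}\label{sweep}
There is a finite sequence of exchanges leading from $F_0$ to a fiber normally isotopic to $\tau^nF_0$, whose sizes sum to at most $16\,t_n$. Only tetrahedra meeting $X_n$ occur in the supports, and each occurs at most $16$ times.
\end{proposition}

\subsection{Blocks}
Consider families $\FF$ of disjoint normal surfaces, consisting of $F_0$, $\tau^nF_0$, the links of all vertices of $X$, and finitely many further fibers and spheres in $X_n$. Such a family cuts each face into three corner triangles, some \emph{rectangles}, and exactly one \emph{hexagon}. It cuts each tetrahedron into balls, which we call \emph{chambers}. A chamber meets the boundary of its tetrahedron in a connected set. If this set contains an annulus of rectangles closing up on itself, it equals that annulus, and the chamber is a product between two disks.

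Consequently, a complementary region of $\FF$ containing no vertex and no hexagon is an $I$--bundle. As $X$ has no closed one-sided surface, the bundle is a product. In this case we say that its two boundary components are \emph{parallel}. They are normally isotopic, and every subarc of an edge in the region runs from one to the other.

Choose $\FF$ maximal, subject to the condition that every complementary region in $X_n$ contains a vertex or a hexagon. The family with no further members satisfies the condition, and a maximal family exists because every member is separating and $X_n$ meets only finitely many simplices.

Let $F,F'$ be consecutive fibers of $\FF$. The \emph{block} $N$ between them is the complementary region of $\FF$ adjacent to both. It is the product between $F$ and $F'$ with finitely many balls removed. It contains no vertex and at least one hexagon. Maximality gives:
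\begin{itemize}
\item[$(*)$] Every normal fiber or normal sphere in the interior of $N$ is parallel to a component of $\partial N$.
\end{itemize}

The components of the intersection of $N$ with the edges are called \emph{segments}. The sides of a rectangle or hexagon in $N$ are alternately segments and arcs of $\partial N$. Its segments lie on distinct edges.

\subsection{A starting segment}

\begin{lemma}\label{start}
After interchanging $F$ and $F'$ if necessary, there is a segment $e$ of $N$ with one of the following properties.
\begin{itemize}
\item[(a)] It joins $F$ to a spherical component of $\partial N$.
\item[(b)] Both of its ends lie on a single piece of $F$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $T$ be the union of the segments. The block is obtained from $\partial N\cup T$ by attaching $2$--cells and $3$--cells, so $\partial N\cup T$ is connected. If $\partial N$ contains a sphere, this gives (a). Assume from now on that $N\cong S\times[0,1]$. We follow the thin position method of \cite{Gabai,Thompson}.

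\emph{Step 1. Thin position.}
Among the projections $h\colon N\to[0,1]$ of product structures with $h|_T$ Morse and with distinct critical values, choose one for which $h|_T$ has the fewest critical points. Subject to this, minimize the number of pairs consisting of a local minimum and a higher local maximum. Perturb $h$ to be generic with respect to the faces, and write $L_y=h^{-1}(y)$.

An \emph{upper disk} at a regular level $y$ of $h|_T$ is an embedded disk $E$ with $\partial E=\sigma\cup\alpha$, where $\sigma=E\cap T$ is an arc whose interior lies above $L_y$, and $\alpha\subset L_y$. The interior of $E$ may meet $L_y$. Define \emph{lower disks} symmetrically. Then:
\begin{itemize}
\item[$(**)$] At one level, an upper disk and a lower disk cannot be disjoint, nor can they meet in just one common end of their arcs $\sigma$.
\end{itemize}
Otherwise, isotope $T$ across both disks, so that the two arcs $\sigma$ become horizontal. If they share an end, their union can then be made monotone, which removes critical points. If not, perturb the first to have a single maximum just below $y$, and the second to have a single minimum just above $y$. This either removes critical points, or lowers a maximum past a minimum while raising that minimum. Each outcome contradicts the choice of $h$.

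\emph{Step 2. No minimum lies below a maximum.}
Suppose otherwise. Then $h|_T$ has consecutive critical values $a<b$, with a minimum at $a$ and a maximum at $b$. We first find $y\in(a,b)$ such that $L_y$ is transverse to the triangulation and has no returning arc.

Assume that there is no such $y$. An outermost returning arc of $L_y$ cuts off from its rectangle or hexagon an upper or a lower disk, which we call a \emph{bigon}. By $(**)$, the bigons at a given level are all upper or all lower. Just above $a$, there is a small lower disk at the minimum which meets the $2$--skeleton only along $T$, so the bigons there are lower, again by $(**)$. Just below $b$ they are upper. Hence they change from lower to upper at a level $y_0$ that is tangent to a face.

A tangency that does not alter how the arcs pair up the points cannot cause this change. So the tangency is a saddle joining two distinct arcs. One of these bounds the lower bigon, and one of the two resulting arcs bounds the upper bigon. At level $y_0$, the saddle is a cross with four legs ending on $T$, and the two bigons converge to adjacent sectors of the cross. The union of these sectors is a disk bounded by a horizontal arc and a subarc of $T$ containing both a maximum and a minimum. Isotoping $T$ across it removes critical points, a contradiction.

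Thus some $L_y$ with $a<y<b$ has no returning arc. Take its filling $L^*$ in the interior of $N$. It is normal and admissible. By $(*)$ it has no spherical component, and it is parallel to $F$ or to $F'$. The fibers $L_y$ and $L^*$ have the same points, so they divide $T$ in the same way. But the minimum at level $a$ lies on a subarc of $T$ below $L_y$ with both ends on $L_y$, and the maximum at level $b$ lies on such a subarc above $L_y$. So $L^*$ is parallel to neither $F$ nor $F'$, a contradiction.

\emph{Step 3. Localizing a disk.}
Two of the three arcs of a hexagon lie on the same component of $\partial N$, so $h|_T$ has a critical point. By Step 2, after reversing $h$ if necessary, the lowest critical point is a maximum. Name the fibers so that $F=L_0$. Extending a small upper disk at this maximum down to $F$ gives a disk $E\subset N$ with $\partial E=e_0\cup\beta$, where $e_0=E\cap T$ is a segment and $\beta=E\cap\partial N\subset F$.

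After untwisting $E$ around $e_0$, we may assume that near $e_0$ it meets the faces only along $e_0$. Among such disks, choose one transverse to the faces away from $e_0$ with the fewest components of intersection. Surgery along an innermost disk shows that there are no circles of intersection. Surgery along an outermost disk, keeping the part containing $e_0$, shows that no arc of intersection has both ends on the same side of a rectangle or hexagon.

If there are no arcs of intersection, then $\beta$ lies on one piece and $e_0$ satisfies (b). Otherwise, take an arc that is outermost in $E$ and cuts off a subdisk missing $e_0$. The corresponding subarc of $\beta$ lies on one piece of $F$, and joins two distinct arcs of a rectangle or hexagon. Any two such arcs are joined by a segment, and that segment satisfies (b).
\end{proof}

\subsection{Crossing a block}
Call two segments of $N$ equivalent if they are joined by a chain of rectangles. A \emph{class} $B$ is the union of the segments in an equivalence class and the rectangles containing them. It is an $I$--bundle over a connected graph. Let $i(B)$ be the number of pairs consisting of a segment of $B$ and a hexagon containing it, and call these hexagons \emph{incident} to $B$. If $N$ has $\nu$ hexagons, then $\sum_Bi(B)=3\nu$.

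Let $e$ be as in Lemma \ref{start}, and let $B_1$ be its class. In case (a), let $K_0$ be the union of $F$ and the sphere met by $e$, and let $D_1$ be empty. In case (b), let $K_0=F$, and let $D_1$ be a disk in a chamber, bounded by $e$ and an arc across the piece containing the ends of $e$. Put $K_1=K_0\cup B_1\cup D_1$.

If some hexagon of $N$ has exactly one segment outside $K_j$, call it $D_{j+1}$, let $B_{j+1}$ be the class of that segment, and put
$$K_{j+1}=K_j\cup B_{j+1}\cup D_{j+1}.$$
Otherwise stop, and let $J$ be the last index. By induction, all segments of $K_j$ have both ends on $K_0$.

Let $W_0$ be a thin collar of $K_0$ in $N$. Obtain a regular neighborhood $W_j$ of $K_j$ from $W_{j-1}$ by adding a much thinner neighborhood of the new cells. Let $\Sigma_j$ be the frontier of $W_j$ in $N$.

Each $\Sigma_j$ is admissible. Indeed, adding $D_j$ together with its new segment changes the frontier by an isotopy, and adding $e$ in case (a) tubes the sphere to the fiber. Then add the rectangles of $B_j$ one at a time, each adjacent to a segment already present. If its other segment is new, the effect is an isotopy, and otherwise it is a compression. Let $G_j$ denote the fiber component of $\Sigma_j$.

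\begin{lemma}\label{class_exchange}
For $1\leq j\leq J$, there is an exchange between $G_{j-1}$ and $G_j$ of size at most $2\,i(B_j)$. Each tetrahedron in its support has a face containing a hexagon incident to $B_j$.
\end{lemma}

\begin{proof}
Let $B$ be the part of $B_j$ outside the interior of $W_{j-1}$. It is an $I$--bundle whose $\partial I$--bundle is $B\cap\Sigma_{j-1}$. Put $\beta=D_j\cap\Sigma_{j-1}$, which is an arc or empty. The surface $\Sigma_j$ contains $\Sigma_{j-1}\setminus Y$, where $Y$ is a regular neighborhood in $\Sigma_{j-1}$ of the graph $(B\cap\Sigma_{j-1})\cup\beta$.

We claim that the components of $Y$ are elementary. Since $\beta$ is homotopic to an $I$--fiber of $B$ relative to its ends, it suffices to show that the stabilizer $H\leq\Pi$ of a lift $\wt B$ is trivial or cyclic. If a component of the $\partial I$--bundle of $\wt B$ lies on a lifted sphere, then $\wt B$ is compact and $H$ is trivial. Otherwise the $\partial I$--bundle lies on the plane $\wt G_{j-1}$. If it were connected, $\wt B$ would contain a M\"obius band meeting this plane exactly along its boundary, and we would obtain an embedded projective plane in $\HH^3$.

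So the $\partial I$--bundle consists of two disjoint connected graphs in $\wt G_{j-1}$, each invariant under a subgroup of index at most two in $H$. If $H$ were not cyclic, that subgroup would be a noncyclic subgroup of a surface group, and would contain two elements with crossing axes. A path in the first graph invariant under one element would then meet a path in the second graph invariant under the other. This proves the claim.

Define $U\subset G_{j-1}$ from $\gamma=\partial Y\cap G_{j-1}$ as in Lemma \ref{recognition}. By the claim, $U\subset\Sigma_j$. As its components are nonelementary, $U\subset G_j$, so $U$ is an exchange.

It remains to count. The curves $\partial Y$ cross the $2$--skeleton only on arcs that lie in hexagons and end on segments of $B_j$, once near each such end. There are $2\,i(B_j)$ such ends. If $D_j$ is a hexagon, two of them belong to $\beta$ and give no crossing.

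Now consider a component of $\partial Y$ without crossings. If $j=1$, it lies in a piece of $\Sigma_0$, which is a disk. If $j>1$ and it does not run along $\beta$, it follows an annulus of rectangles, so it lies in a product chamber, and again in a disk piece. In both cases it bounds a disk on the side away from $Y$, so it is not part of $\partial U$. At most two components remain. They occur only for $j>1$, run along $\beta$, and lie in the tetrahedra adjacent to $D_j$.

Thus the $2$--skeleton cuts $\partial U$ into at most $2\,i(B_j)$ arcs and circles, each lying in a tetrahedron of the stated kind. This bounds all three numbers in the definition of size.
\end{proof}

\begin{lemma}\label{last_exchange}
There is an exchange of size at most $2\nu$ between $G_J$ and a fiber parallel to $F'$. Each tetrahedron in its support has a face containing a hexagon of $N$.
\end{lemma}

\begin{proof}
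A returning arc of $\Sigma_J$ would lie in a rectangle or hexagon with exactly one segment outside $K_J$. There is no such rectangle, since classes are added whole, and no such hexagon, since the process has stopped. So a filling $\Sigma^*$ of $\Sigma_J$, taken in the interior of $N$, is normal and admissible. By $(*)$, its fiber component $G^*$ is parallel to $F$ or $F'$. It misses the segment $e\subset K_J$, which has an end on $F$. So it is parallel to $F'$.

Consider a closed curve formed by arcs of $\Sigma_J$ on the boundary of a tetrahedron. If it does not run along a segment of $K_J$, it already bounds a disk piece of $\Sigma_J$, which is a copy of a piece of $K_0$. Otherwise it contains an arc running along a segment of $K_J$, and this arc lies in a hexagon. Each hexagon contains at most one such arc, so there are at most $2\nu$ curves of the second kind.

Choose $\Sigma^*$ to agree with $\Sigma_J$ near the arcs and on the disk pieces of the first kind. Let $U$ be obtained from $G^*$ by deleting the interior of each piece of the second kind, except for a thin collar. Then $U$ is connected and nonelementary, and lies in $\Sigma_J$, hence in $G_J$. By Lemma \ref{recognition} it is an exchange. Its boundary consists of at most $2\nu$ circles, each inside a tetrahedron of the stated kind.
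\end{proof}

\begin{proof}[Proof of Proposition \ref{sweep}]
By Lemmas \ref{class_exchange} and \ref{last_exchange}, the two fibers of a block with $\nu$ hexagons are joined, up to normal isotopy, by exchanges of total size at most $6\nu+2\nu=8\nu$. Exchanges can be reversed, and normal isotopies preserve their sizes and supports. So we can concatenate the sequences for successive blocks.

Each face contains one hexagon, and at most $2t_n$ faces meet $X_n$. The total size is therefore at most $16\,t_n$. A hexagon lies in at most one block and is incident to at most three classes, so it accounts for at most four exchanges. A tetrahedron has four faces, and hence occurs in at most $16$ supports.
\end{proof}

\section{Entropy versus weighted triangulations}\label{Sec-ent_vs_tri}

We can now prove Theorem \ref{ent_vs_tri}. Write $t=t(\TT)$ and $w=w(\TT)$. Terms denoted $O(1)$ may depend on everything except $n$.

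Each tetrahedron of $M$ has $n+O(1)$ preimages meeting $X_n$. So the tetrahedra meeting $X_n$ number $nt+O(1)$, and have total weight $nw+O(1)$. Take the exchanges of Proposition \ref{sweep}, and define the weight of an exchange as the total weight of its support. Their weights sum to at most $16nw+O(1)$.

Divide the sequence into consecutive groups, starting a new group whenever adding the next exchange would bring the weight of the current group to $1/2$ or more. Each group is a single exchange or has weight less than $1/2$, and any two consecutive groups together have weight at least $1/2$. By Lemmas \ref{light} and \ref{composition}, each group can be replaced by a single exchange without increasing the total size. Omitting those of size zero, we obtain $I$ exchanges of sizes $p_1,\dots,p_I\geq1$, where
$$I\leq64nw+O(1),\qquad\sum_jp_j\leq16nt+O(1).$$

On $F_0$, mark every piece, and let $u$ be an equivariant lift of the homotopy equivalence $F_0\to X\to S$. This is a gauge whose stretch $m_0$ is independent of $n$. Apply Proposition \ref{transfer} to the exchanges in turn, and write $k_j$ and $q_j=p_j+k_j$ for the numbers occurring there. The number of marked pieces never becomes negative, so $\sum_jk_j\leq\sum_jp_j+O(1)$. Hence
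$$\sum_jq_j\leq32nt+O(1).$$
Let $m$ be the stretch of the final gauge. Using $\log x\leq\log\Lambda+x/\Lambda$, we get
\begin{align*}
\log m&=\log m_0+4\sum_j\log(4q_j/\eps)\\
&\leq\log m_0+4I\log\Lambda+\frac{16}{\eps\Lambda}\sum_jq_j\\
&\leq n\left(256\,w\log\Lambda+\frac{512\,t}{\eps\Lambda}\right)+O(1).
\end{align*}

Fix an essential transverse simple closed curve $\alpha\subset F_0$, crossing the $2$--skeleton $a$ times. The final fiber is normally isotopic to $\tau^nF_0$, so it contains a curve homotopic to $\tau^n\alpha$ with $a$ crossings. By (G1), an element of $\Pi$ representing this curve moves some point of $\HH^2$ by at most $am$. Thus $|\tau^n\alpha|\leq am$. Taking logarithms, dividing by $n$, and applying (\ref{growth}) proves Theorem \ref{ent_vs_tri}. \qed

\section{Volume versus weighted triangulations}\label{Sec-vol_vs_tri}

Here we construct the triangulation required by Theorem \ref{vol_vs_tri}.

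\emph{Step 1. The vertices.}
The function $r(x)=\min(\inj(x),1/20)$ is $1$--Lipschitz, and $r\geq\eps/20$. Let $B_x$ be the open ball of radius $r(x)/20$ about $x$. Comparison with Euclidean balls gives
\begin{equation}\label{ball}
\Vol(B_x)\geq r(x)^3/2000.
\end{equation}
Choose a maximal set $P\subset M$ such that the balls $B_x$, $x\in P$, are disjoint. For any $z\in M$, the ball $B_z$ meets one of them. So some $x\in P$ satisfies $20\,\dist(z,x)\leq r(z)+r(x)\leq2r(z)+\dist(z,x)$, that is, $\dist(z,x)\leq2r(z)/19$.

\emph{Step 2. The tetrahedra.}
Take the Delaunay decomposition of $\HH^3$ determined by the preimage of $P$. Each $3$--cell is the convex hull of the preimage points on a sphere that encloses no such point. If $z$ is the center, the radius is at most $2r(z)/19$. For a vertex $x$ of the cell we then have $r(x)\geq17r(z)/19$, so the cell has diameter at most
$$4r(x)/17\leq1/85.$$
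In particular, the union of the cells at $x$ embeds in $M$. Order $P$, and subdivide each cell by coning from its first vertex, in order of increasing dimension. This subdivision is equivariant and adds no vertices. It descends to a fine triangulation $\TT$ of $M$.

\emph{Step 3. The counts.}
A neighbor $y$ of a vertex $x$ lies within $4r(x)/17$ of $x$, and has $r(y)\geq13r(x)/17$. So the neighbors are the centers of disjoint balls of radius $13r(x)/340$, inside a ball of radius $93r(x)/340<0.014$. At this scale, hyperbolic and Euclidean ball volumes differ by a factor less than $1.001$. Hence $x$ has at most $1.001\cdot(93/13)^3<400$ neighbors. Its link is a triangulated sphere, so $x$ lies in fewer than $800$ tetrahedra. By (\ref{ball}),
$$t(\TT)\leq200\,|P|\leq200\cdot2000\cdot(20/\eps)^3\cdot\Vol(M)\leq10^{10}\,\eps^{-3}\,\Vol(M).$$

Let $\Delta$ be a tetrahedron of positive weight, with a vertex $x$. Then $r(x)\geq1/20-1/85>1/27$, so $\Vol(B_x)>(4\cdot10^7)^{-1}$. On $B_x$ we have $\inj\leq\min_\Delta\inj+0.02$. Therefore
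$$\kappa(\Delta)\leq5\cdot10^7\int_{B_x}\frac{\mathrm{dvol}}{1+\inj}.$$
Summing over all pairs $(\Delta,x)$ and dividing by four gives
$$w(\TT)\leq200\cdot5\cdot10^7\int_M\frac{\mathrm{dvol}}{1+\inj}=10^{10}\cdot\frac{\Vol(M)}{\Rad(M)}.$$
Both bounds of Theorem \ref{vol_vs_tri} are established. \qed

\section{Entropy versus volume: With mean radius}\label{Sec-main}

\begin{proof}[Proof of Theorem \ref{main}]
Write $R=\Rad(M)$. Apply Theorem \ref{ent_vs_tri} to the triangulation of Theorem \ref{vol_vs_tri}, with $\Lambda=R/\eps^4$. This gives
$$\Ent(\phi)\leq10^{10}\cdot\frac{\Vol(M)}{R}\cdot\left(256\log(R/\eps^4)+512\right).$$
The number $A=2+R+1/\Syst(M)$ is at least $\max(3,R,1/\eps)$. So the last factor is at most $(5\cdot256+512)\log A<10^4\log A$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{main_corollary}]
Let $s=\Syst(M)\geq2$. By monotonicity we may replace $\Rad(M)$ by $1+s/2$ in Theorem \ref{main}. Then (1) follows from $3+s/2+1/s\leq s^3$. Part (2) follows from $\log(2+R+1/s)\leq\log(2+R)+\log(1+1/s)$.
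\end{proof}

\section{Entropy versus volume: With arithmeticity}\label{Sec-arithmetic}

We deduce Theorem \ref{main_arithmetic} from three known estimates. The first two are also the arithmetic input of \cite[Section 8]{Liu}. Let $M$ be arithmetic, with invariant trace field of degree $d\geq2$ and absolute discriminant $D$. Write $M_{<r}$ for the subset where $\inj<r$.

\begin{enumerate}
\item[(A)] There is a universal $c_1>0$ with $\Syst(M)\geq c_1(\log d)^{-3}$. This follows from Dobrowolski's bound on Mahler measures \cite{Dobrowolski}; see \cite[Section 8]{Liu}.
\item[(B)] There is a universal $\eta>0$ such that, for every $r>0$,
$$\Vol(M_{<r+\eta d})\leq c_2(r)\cdot\Vol(M)\cdot D^{-4/9},$$
where $c_2(r)$ depends only on $r$. If $M$ is congruence, the factor $\Vol(M)$ can be replaced by $\Vol(M)^{11/12}$. This is due to Fr\k{a}czyk \cite[Theorem 3]{Fraczyk}.
\item[(C)] For a fixed closed arithmetic $M_0$, there are $c_3,\mu>0$ such that every congruence cover $M$ of $M_0$ satisfies $\Vol(M_{<r})\leq e^{c_3r}\,\Vol(M)^{1-\mu}$ for all $r>1$ \cite[Theorem 1.12]{Seven}.
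\end{enumerate}

\begin{proof}[Proof of Theorem \ref{main_arithmetic}]
For any $r>0$, the definition of the mean radius gives
\begin{equation}\label{split}
\frac1{\Rad(M)}\leq\frac1{1+r}+\frac{\Vol(M_{<r})}{\Vol(M)}.
\end{equation}
By Minkowski's bound, $D$ grows at least exponentially in $d$. So (B) and (\ref{split}) give $\Rad(M)\geq c_4d$ for a universal $c_4>0$. Replace $\Rad(M)$ by $\max(1,c_4d)$ in Theorem \ref{main}, and apply (A). This proves (1).

For (2), take a sequence of congruence manifolds whose volumes tend to infinity. After passing to a subsequence, either $d\to\infty$ or $d$ is bounded. In the first case, (1) applies. In the second, the systoles are bounded below by (A), and the sequence Benjamini--Schramm converges to $\HH^3$ by (B), so Corollary \ref{main_corollary} applies.

For (3), take $r=(\mu/2c_3)\log\Vol(M)$ in (C) and (\ref{split}). For large volume, this gives $\Rad(M)\geq c_5\log\Vol(M)$, where $c_5>0$ depends only on $M_0$. Since $\Syst(M)\geq\Syst(M_0)$, the assertion follows from Theorem \ref{main}.
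\end{proof}

\end{document}
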